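\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\Comm}{{\rm Comm}}
\newcommand{\proof}{\noindent{\it Proof.}\quad}
\newcommand{\hB}{\hspace*{\fill}$\Box$\par\medskip}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ddd}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{kor}[prop]{Corollary}

\title{Invariant distributions and multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be an arbitrary lattice in $G=PSL(2,\R)$, and let $\phi$ be the
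$\Gamma$-invariant distribution on the circle at infinity which belongs to a
cusp form. A closed horocycle, a closed geodesic or a circle determines a
Fourier expansion of $\phi$. The regularity theory of invariant distributions
shows that the normalized coefficients $a_n$ are bounded in mean square and do
not correlate with additive characters. We determine exactly when they
correlate with multiplicative functions. If $\Gamma$ is arithmetic and the
expansion is taken at a cusp, then let $a_n^c$ be the coefficients of the
congruence part of $\phi$. In all other cases put $a_n^c:=0$. We prove:\\[1ex]
{\em The estimate
$$\sum_{n\le N}h(n)\,e^{2\pi i n\theta}\,(a_n-a_n^c)=o(N)$$
holds uniformly for all $\theta\in\R$ and all multiplicative functions $h$ with
a given bound on the mean square. If $a^c\ne0$, then the sequence $(a_n)$ does
correlate with such a function $h(n)e^{2\pi in\theta}$.}\\[1ex]
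Thus Hecke's theory is the only source of multiplicativity for cusp forms on
Fuchsian lattices. In particular, the coefficients of cusp forms for
non-arithmetic lattices, and of purely noncongruence cusp forms, are orthogonal
to the M\"obius function, to characters of arbitrary conductor, and to the
coefficients of all cuspidal $L$-functions on $GL(m)$. The main step is a
Rankin--Selberg type estimate for two unrelated lattices.
\end{abstract}

\tableofcontents

\section{Statement of the result}
\subsection{Introduction and statement of the main theorem}

The group $G=PSL(2,\R)$ acts on the hyperbolic plane $X$ and on its boundary
$\partial X=\R\cup\{\infty\}$. Let $\Gamma\subset G$ be a lattice. It may be
cocompact or not, arithmetic or not, and it may have torsion. Invariant measures
on quotients of $G$ by lattices are normalized to have mass one. We write
$e(x):=e^{2\pi ix}$.

For $\lambda\in\C$ let $V_\lambda$ be the bundle of
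$(\frac12-\lambda)$-densities. An orientation preserving local diffeomorphism
$k$ acts on its sections by $k^*\phi=(k')^{\frac12-\lambda}\,\phi\circ k$.
A distribution
$\phi\in C^{-\infty}(\partial X,V_\lambda):=C^\infty(\partial X,V_{-\lambda})^*$
has the matrix coefficients
$$F_f(g):=\langle g^*\phi,f\rangle\ ,\qquad g\in G,\quad
f\in C^\infty(\partial X,V_{-\lambda})\ .$$
If $\phi$ is $\Gamma$-invariant, then these are functions on $\Gamma\backslash G$.

\begin{ddd}
A $\Gamma$-invariant distribution $\phi$ is a {\em cusp form} if every $F_f$ is
bounded, has integral zero, and has vanishing constant terms at the cusps of
$\Gamma$.
\end{ddd}

The boundary values of Maass cusp forms of eigenvalue $\frac14-\lambda^2\neq0$
are cusp forms in this sense. So are the boundary values of holomorphic cusp
forms of even weight $1-2\lambda$. See \cite{schmid} for this dictionary.

\begin{ddd}
A {\em periodic chart} for $\Gamma$ is an orientation preserving local
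diffeomorphism $\kappa:\R\to\partial X$ of the form $\kappa(t)=g_t\xi$, where
$\xi\in\partial X$ and $(g_t)$ is a one-parameter subgroup of $G$ with
$g_1\in\Gamma$. It is called parabolic, hyperbolic or elliptic according to the
type of $(g_t)$. If $\kappa^*\phi=\sum_{n\in\Z}b_ne(nt)$, then the
{\em normalized coefficients} of $\phi$ are
$$a_n:=n^{\lambda}b_n\ ,\qquad n\ge1\ .$$
\end{ddd}

For a parabolic chart these are the usual normalized Fourier coefficients at a
cusp. For the other two types they are, up to Gamma factors, the periods of the
cusp form against the characters of a closed geodesic or of a circle. The
coefficients with $n<0$ are covered by passing to $\bar\phi$.

Schmid \cite{schmid}, Bernstein and Reznikov \cite{br}, and Bunke and Olbrich
\cite{bo} showed that $\phi$ has regularity ${\rm Re}(\lambda)-\frac12$, up to an
arbitrarily small loss. For the coefficients this means
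$$\sum_{n\le N}a_ne(n\theta)=O(N^{\frac12+\epsilon})$$
uniformly in $\theta$, while $\sum_{n\le N}|a_n|^2$ grows linearly. In these
respects all lattices behave alike. On the other hand, the coefficients of a
Hecke eigenform at a cusp are multiplicative, whereas for non-arithmetic
$\Gamma$ they are expected to behave like independent random variables. We ask
when any trace of multiplicativity is present.

\begin{ddd}
For $B\ge1$ let $\cM_B$ be the set of multiplicative functions
$h:\{1,2,\dots\}\to\C$ such that $\sum_{n\le x}|h(n)|^2\le Bx$ for all $x\ge1$.
\end{ddd}

We call a chart {\em modular} if it is parabolic and $\Gamma$ is arithmetic.
After conjugation we can then assume that $\Gamma$ is commensurable with
$PSL(2,\Z)$ and that $(g_t)$ fixes $\infty$. Choose a normal subgroup
$\Gamma_0\subset PSL(2,\Z)$ of finite index which is contained in $\Gamma$, and
let $\Gamma_0^c$ be the smallest congruence subgroup containing it. The
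{\em congruence part} $\phi^c$ is the average of the $\gamma^*\phi$ over
$\gamma\in\Gamma_0\backslash\Gamma_0^c$. We will see in Subsection \ref{kernel}
that it is a cusp form for $\Gamma$ and does not depend on the choices.

\begin{ddd}
If $\kappa$ is modular, then we let $a_n^c$ be the normalized coefficients of
$\phi^c$. Otherwise we put $a_n^c:=0$.
\end{ddd}

\begin{theorem}\label{main}
Let $\phi$ be a cusp form for a lattice $\Gamma\subset G$, and let $\kappa$ be a
periodic chart.
\begin{enumerate}
\item For every $B\ge1$ we have
$$\lim_{N\to\infty}\ \sup_{h\in\cM_B}\ \sup_{\theta\in\R}\
\frac1N\Big|\sum_{n\le N}h(n)\,e(n\theta)\,(a_n-a_n^c)\Big|=0\ .$$
\item If $a^c_n\ne0$ for some $n$, then there are $B$, $h\in\cM_B$ and $\theta$
such that $\frac1N\sum_{n\le N}h(n)e(n\theta)a_n$ has a non-zero limit.
\end{enumerate}
\end{theorem}

The proof rests on an estimate for the correlation of two cusp forms. Let
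$\Gamma',\phi',\kappa',F'_{f'},a'_n$ be a second set of data, and let $p,q$ be
coprime positive integers.

\begin{ddd}\label{res}
A number $\theta\in\R$ is {\em resonant for $(p,q)$} if there is $c\in G$ with
the following three properties.
\begin{enumerate}
\item $\kappa'(pt)=c\,\kappa(qt+\theta)$ for all $t$.
\item $\Gamma$ and $c^{-1}\Gamma'c$ are commensurable.
\item For some $f,f'$ the functions $F_f$ and $F'_{f'}(c\,\cdot)$ are not
orthogonal on $(\Gamma\cap c^{-1}\Gamma'c)\backslash G$.
\end{enumerate}
\end{ddd}

\begin{theorem}\label{corr}
If the compact set $\Theta\subset\R$ contains no number which is resonant for
$(p,q)$, then
$$\sup_{\theta\in\Theta}\Big|\sum_{m\le M}a_{pm}\overline{a'_{qm}}\,
e(pm\theta)\Big|=o(M)\ .$$
\end{theorem}

\noindent\underline{Remarks:}
\begin{enumerate}
\item In Theorem \ref{main} the function $h$ may depend on $N$, and it need not
be bounded. The second point is essential for the dichotomy. For Ramanujan's
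$\Delta$ one has $\sum_{n\le N}|a_n|=o(N)$ \cite{ems}, so bounded functions do
not detect Hecke eigenforms.
\item If $\Gamma$ and $\Gamma'$ are unrelated, then the sum in Theorem \ref{corr}
is not given by a Rankin--Selberg integral over a finite-area surface.
\item Our argument gives no rate of convergence, and it does not give
cancellation in sums over primes.
\end{enumerate}

\subsection{Idea of the proof}

A smoothed partial sum of the Fourier series of $\phi$ at frequency $1/y$ is,
up to a small error, the restriction of a matrix coefficient $F_f$ to a curve in
$\Gamma\backslash G$. Locally this curve looks like a horocycle, and its length
is of order $1/y$ (Section \ref{wave}). A sum
$\sum_m a_{pm}\overline{a'_{qm}}$ therefore becomes an integral over a curve in
$\Gamma\backslash G\times\Gamma'\backslash G$.

As $y\to0$ such curves converge to joinings of two horocycle flows. Ratner has
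classified the ergodic joinings. We show that a non-trivial one can only occur
if the two parametrizations of $\partial X$ differ by a commensuration (Section
\ref{join}). This gives Theorem \ref{corr}.

If the chart is not modular, then there are very few relevant commensurations.
If it is modular, then every rational affine map is one. In this case we
decompose $F_f$ under the congruence kernel. We show that the stabilizer of a
non-trivial representation of this kernel is integral at almost all primes, and
this yields the orthogonality which excludes resonance (Section \ref{comm}).

In both cases the sequences $(a_{pm}-a^c_{pm})_m$, for $p$ a large prime, turn
out to be pairwise orthogonal. A version of K\'atai's criterion concludes the
proof (Section \ref{fin}).

\subsection{Specializations}

\subsubsection{Non-arithmetic and noncongruence cusp forms}

Assume that $\Gamma$ is not arithmetic, or that the chart is modular and
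$\phi^c=0$. Then $a^c=0$. The set $\cM_1$ contains the M\"obius function $\mu$
and all functions $\chi(n)n^{it}$, where $\chi$ is a Dirichlet character. By
Rankin--Selberg theory the coefficients $\lambda_\pi(n)$ of a unitary cuspidal
automorphic representation $\pi$ of $GL(m)$ over $\Q$ belong to some $\cM_B$.

\begin{kor}\label{moeb}
If $a^c=0$, then the sums
$$\sum_{n\le N}\mu(n)a_ne(n\theta)\ ,\qquad
\sum_{n\le N}\chi(n)n^{it}a_ne(n\theta)\ ,\qquad
\sum_{n\le N}\lambda_\pi(n)a_ne(n\theta)$$
are $o(N)$, uniformly in $\theta$, $\chi$ and $t\in\R$.
\end{kor}

Note that there is no relation between $N$ and the conductor of $\chi(n)n^{it}$.
We also obtain a criterion for arithmeticity.

\begin{kor}\label{euler}
If the coefficients of a cusp form in a parabolic chart are multiplicative, with
$a_1=1$, then $\Gamma$ is arithmetic and $a_n=a_n^c$ for all $n$.
\end{kor}

For example, no cusp form for a non-arithmetic Hecke triangle group has an
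$L$-function with an Euler product, whatever the shape of the local factors.

\subsubsection{Closed geodesics and circles}

For hyperbolic and elliptic charts we always have $a^c=0$. Thus Corollary
\ref{moeb} holds for every cusp form on every lattice. This includes the toric
periods of Hecke eigenforms on the modular surface and on compact arithmetic
surfaces.

\subsubsection{Arithmetic progressions}

For a Hecke eigenform the subsequence $(a_{qn})_n$ is essentially proportional
to $(a_n)_n$. For a chart which is not modular it approaches white noise in the
following sense. Let $v:=\lim\frac1N\sum_{n\le N}|a_n|^2$ (see Proposition
\ref{mean}).

\begin{kor}\label{gauss}
Assume that $\kappa$ is not modular, and let $w\in C_c^\infty(0,\infty)$. Let
$t$ be uniformly distributed in $[0,1]$. If first $N\to\infty$ and then
$q\to\infty$ through the primes, then
$$N^{-\frac12}\sum_{n\ge1}a_{qn}w(n/N)e(nt)$$
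converges in law to a rotation invariant complex Gaussian of variance
$v\int|w|^2$.
\end{kor}

Corollaries \ref{euler} and \ref{gauss} are proved in Subsection \ref{kors}.

\subsection{Related results}

\subsubsection{Regularity and size of the coefficients}

The paper \cite{bo} bounds the Sobolev regularity of invariant distributions of
geometrically finite groups in all dimensions. We only use the boundedness of
the $F_f$, which underlies the H\"older estimate of \cite{schmid}. Bounds of the
form $a_n=O(n^{1/3+\epsilon})$ for general lattices are due to Good \cite{good}
and Bernstein and Reznikov \cite{br2} at cusps, and to Reznikov \cite{rez} for
circles. Such bounds concern the size of $a_n$ and do not distinguish Hecke
eigenforms from other cusp forms. The mean square asymptotics of Proposition
\ref{mean} is classical. We include it because its proof is short.

\subsubsection{Orthogonality to multiplicative functions}

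For cusp forms on $PSL(2,\Z)$, Fouvry and Ganguly \cite{fg} proved a strong
quantitative estimate for $\sum\mu(n)a_ne(n\theta)$. They use the Hecke
relations. We know of no earlier result of this kind for non-arithmetic lattices
or for general noncongruence forms.

The bilinear criterion goes back to Daboussi and K\'atai \cite{katai}. An
extension to unbounded sequences is given in \cite{cpz}. The idea of combining
it with Ratner's joinings is due to Bourgain, Sarnak and Ziegler \cite{bsz}, who
treat the values of a function along a fixed horocycle orbit. Here it is applied
on the Fourier side. Joint equidistribution of two shifted closed horocycles was
used by Marklof and Str\"ombergsson \cite{ms}. General results on expanding
translates of curves are due to Shah \cite{shah1,shah2} and Yang \cite{yang}. We
prove the uniform version which we need directly, by the linearization method of
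Dani and Margulis \cite{dm}.

\subsubsection{Noncongruence subgroups}

Serre and Thompson \cite{thompson} and Berger \cite{berger} used the congruence
subgroup property of $SL(2,\Z[1/p])$ to show that the Hecke operator $T_p$ of a
noncongruence subgroup factors through its congruence closure. Proposition
\ref{stab} follows this idea. It treats arbitrary elements of the commensurator,
and for this it also needs an argument of Deligne \cite{deligne}. Calegari,
Dimitrov and Tang \cite{cdt} characterize congruence forms by the denominators
of their coefficients. Theorem \ref{main} is an analytic characterization, which
also applies to Maass forms.

\section{Fourier coefficients and matrix coefficients}\label{wave}
\subsection{The wavelet transform}

Let $u_t,d_y\in G$ be given by $u_t(s)=s+t$ and $d_y(s)=ys$, and let
$U:=\{u_t\:|\:t\in\R\}$. For $\sigma\in\R$ put
$$X_\sigma:=\begin{pmatrix}0&1\\-\sigma&0\end{pmatrix}\ ,\qquad
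k_\sigma(t):=\exp(tX_\sigma)(0)\ .$$
The vector field of $X_\sigma$ is $(1+\sigma s^2)\partial_s$, and the Schwarzian
derivative of $k_\sigma$ is $2\sigma$. We have
\begin{equation}\label{scale}
d_y^{-1}(yX_\sigma)d_y=X_{y^2\sigma}\ ,\qquad
k_\sigma(t+ys)=\exp(tX_\sigma)\,d_y\,k_{y^2\sigma}(s)\ .
\end{equation}
A quadratic vector field which is positive at $0$ is conjugate to some $X_\sigma$
under the stabilizer of $0$. Hence every periodic chart has the form
$\kappa=m\,k_\sigma$ with $m\in G$ and $g_t=m\exp(tX_\sigma)m^{-1}$. It is
parabolic if and only if $\sigma=0$. By (\ref{scale}), for $q>0$,
\begin{equation}\label{resc}
\kappa(qt+\theta)=g_\theta\,m\,d_q\,k_{q^2\sigma}(t)\ .
\end{equation}

We regard Schwartz functions on $\R$ as smooth sections of $V_{-\lambda}$. For a
distribution section $\psi$ of $V_\lambda$ over $\R$ we put
$$W_f\psi(t,y):=\langle(u_td_y)^*\psi,f\rangle
=y^{\frac12-\lambda}\int\psi(t+ys)f(s)\,ds\ .$$

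\begin{lem}\label{approx}
Fix $\sigma\in\R$ and a Schwartz function $f$. Then, as $y\to0$,
$$W_f\big((mk_\sigma)^*\phi\big)(t,y)=F_f\big(m\exp(tX_\sigma)d_y\big)+o(1)$$
uniformly in $m\in G$ and $t\in\R$. If $\sigma=0$, then the error vanishes.
\end{lem}
\proof
By the uniform boundedness principle $f\mapsto\sup|F_f|$ is a continuous
seminorm. Put $\psi:=(mk_\sigma)^*\phi$, and assume first that $f$ has compact
support. By (\ref{scale}) we have $W_f\psi(t,y)=F_{f_y}(m\exp(tX_\sigma)d_y)$,
where $f_y$ is the push-forward of $f$ under $k_{y^2\sigma}$. Since $f_y\to f$
in $C^\infty$, the assertion follows in this case.

The same formula gives $|W_f\psi(t,y)|\le C\|f\|_{C^r}$ for small $y$ and $f$
supported in $[-1,1]$, with $C,r$ independent of $m,t,y$. A Schwartz function
can be written as $f=\sum_{j\in\Z}f_j(\cdot-j)$, where the $f_j$ are supported
in $[-1,1]$ and decrease rapidly. Then
$W_f\psi(t,y)=\sum_jW_{f_j}\psi(t+jy,y)$ is bounded by a fixed Schwartz seminorm
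of $f$. The general case now follows by density.
\hB

Let $w\in C_c^\infty(0,\infty)$. We say that the Schwartz function $f$ is
{\em associated with} $w$ if $\int f(s)e(\eta s)ds$ equals
$\eta^\lambda w(\eta)$ for $\eta>0$ and vanishes for $\eta\le0$. Then
\begin{equation}\label{four}
W_f(\kappa^*\phi)(t,y)=y^{\frac12}\sum_{n\ge1}a_n\,w(ny)\,e(nt)\ .
\end{equation}

\subsection{The mean square}

\begin{lem}\label{equi}
Let $m_j\to m$ in $G$ and $y_j\to0$. Then the curves
$[0,1]\ni t\mapsto\Gamma m_j\exp(tX_\sigma)d_{y_j}$ become equidistributed in
$\Gamma\backslash G$.
\end{lem}
\proof
For $\sigma=0$, and with any interval in place of $[0,1]$, this is the
equidistribution of expanding horocycle arcs. It is a standard consequence of
the mixing of the geodesic flow, see \cite{em}. In general we have
$\exp(sX_\sigma)=u_{k_\sigma(s)}l(s)$ for small $s$, where $l(s)=1+O(s)$ is lower
triangular. Conjugation by $d_y^{-1}$, $y\le1$, keeps $l(s)$ close to $1$, and
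$k_\sigma'(s)=1+O(s)$. We obtain the assertion by cutting $[0,1]$ into short
intervals.
\hB

\begin{prop}\label{mean}
There is $v\ge0$ such that $\sum_{n\le N}|a_n|^2=vN+o(N)$. If $f$ is associated
with $w$, then $\int_{\Gamma\backslash G}|F_f|^2=v\int|w|^2$. If $\kappa$ is
parabolic and $v=0$, then all $a_n$ vanish.
\end{prop}
\proof
By (\ref{four}), Parseval's identity and the two lemmas,
$$y\sum_n|a_n|^2|w(ny)|^2\longrightarrow\int_{\Gamma\backslash G}|F_f|^2
\qquad(y\to0)\ .$$
By polarization the measures $y\sum_n|a_n|^2\delta_{ny}$ converge vaguely on
$(0,\infty)$. Replacing $y$ by $ry$ shows that the limit is homogeneous of degree
one. So it is $v$ times Lebesgue measure. Summation over dyadic intervals gives
first $\sum_{n\le N}|a_n|^2=O(N)$, and then the asymptotic formula.

If $v=0$, then $F_f=0$ for every associated $f$. If in addition $\sigma=0$, then
the left hand side of (\ref{four}) vanishes identically.
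\hB

\section{Joinings}\label{join}
\subsection{Limits of pairs of curves}

Let $\Gamma_1,\Gamma_2$ be lattices and $Y_i:=\Gamma_i\backslash G$. A
{\em joining} is a probability measure on $Y_1\times Y_2$ which is invariant
under the diagonal right action of $U$ and projects to the invariant measures of
the factors.

Let $\cC$ be the countable set of those $c\in G$ for which $\Gamma_1$ and
$c^{-1}\Gamma_2c$ are commensurable. For $c\in\cC$ and $r\in\R$ let $\nu_{c,r}$
be the image of the invariant measure of
$(\Gamma_1\cap c^{-1}\Gamma_2c)\backslash G$ under
$$g\mapsto(\Gamma_1g,\Gamma_2cgu_r)\ .$$
It depends on $c$ only through the double coset $\Gamma_2c\Gamma_1$.

\begin{theorem}[Ratner \cite{ratner83}]\label{ratner}
An ergodic joining is either the product measure or one of the measures
$\nu_{c,r}$.
\end{theorem}

Fix $\sigma_1,\sigma_2\in\R$. Let $m_{i,j}\to m_i$ in $G$ and $y_j\to0$ as
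$j\to\infty$, and put
$$x_{i,j}(t):=m_{i,j}\exp(tX_{\sigma_i})d_{y_j}\ .$$
Let $\nu_j$ be the image of Lebesgue measure on $[0,1]$ under
$t\mapsto(\Gamma_1x_{1,j}(t),\Gamma_2x_{2,j}(t))$. By Lemma \ref{equi} the
sequence $(\nu_j)$ is tight.

\begin{prop}\label{limit}
Let $\nu$ be a weak limit of $(\nu_j)$, and put $c_0:=m_2m_1^{-1}$. If
$\sigma_1\ne\sigma_2$ or $c_0\notin\cC$, then $\nu$ is the product measure.
Otherwise $\nu$ is an average of the product measure and the measures
$\nu_{c_0,r}$, $r\in\R$.
\end{prop}
\proof
We can assume that $\nu_j\to\nu$. By (\ref{scale}) we have
$x_{i,j}(t+ry_j)=x_{i,j}(t)\exp(rX_{y_j^2\sigma_i})$, and the last factor tends
to $u_r$. Hence $\nu$ is a joining. Since the horocycle flows are ergodic,
almost all ergodic components of $\nu$ are joinings.

Fix $c\in\cC$ such that
\begin{equation}\label{bad}
\sigma_1\ne\sigma_2\quad\mbox{or}\quad c_0\notin\Gamma_2c\Gamma_1\ .
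\end{equation}
In view of Theorem \ref{ratner} and the countability of $\cC$ it suffices to show
for every $T>0$ that $\nu(S)=0$, where
$$S:=\{(\Gamma_1g,\Gamma_2cgu_r)\:|\:g\in G,\ |r|\le T\}\ .$$

{\em Step 1: a neighbourhood of $S$.} Let $0<\eta<1$ and $T':=2T/\eta$. For
$\epsilon>0$ and
$P=\pm\left(\begin{smallmatrix}\alpha&\beta\\\gamma&\delta\end{smallmatrix}\right)\in G$
put
$$|P|:=\max\left(\frac{|\beta|}{T'},\frac{|\gamma|}{\epsilon},
\frac{|\alpha-\delta|}{\epsilon}\right)\ .$$
The sets $B_\epsilon:=\{|P|\le1\}$ are compact. They decrease to
$\{u_r\:|\:|r|\le T'\}$ as $\epsilon\to0$.

The sets $\Gamma_2c\Gamma_1$ and $\cD:=\Gamma_1c^{-1}\Gamma_2c\Gamma_1$ are
finite unions of cosets of $\Gamma_1$, so they are closed and discrete. If
$d\ne1$ and $g^{-1}dg\in U$, then $d$ fixes $g(\infty)$. Thus
$g^{-1}\cD g\cap U=\{1\}$ for almost all $g$. We choose a compact set $K$ of such
$g$ whose image in $Y_1$ has measure greater than $1-\eta$. By compactness there
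are $\epsilon>0$ and an open set $K'\supset K$ such that
$$g^{-1}\cD g\cap B_\epsilon B_\epsilon^{-1}=\{1\}$$
for all $g\in K'$. This then holds for all $g\in\Gamma_1K'$. We fix this
$\epsilon$. It has the following property.
\begin{quote}
$(*)$\quad If $x_1\in\Gamma_1K'$ and $x_2\in G$, then at most one
$c'\in\Gamma_2c\Gamma_1$ satisfies $|x_1^{-1}c'^{-1}x_2|\le1$.
\end{quote}
Let $O\subset Y_1\times Y_2$ be the open set of all $(\Gamma_1x_1,\Gamma_2x_2)$
such that $x_1\in\Gamma_1K'$ and $|x_1^{-1}c'^{-1}x_2|<\eta$ for some
$c'\in\Gamma_2c\Gamma_1$. It contains the part of $S$ lying over the image of
$K$. Therefore
\begin{equation}\label{port}
\nu(S)\le\eta+\liminf_j\nu_j(O)\ .
\end{equation}

{\em Step 2: the curves leave this neighbourhood.} For $c'\in\Gamma_2c\Gamma_1$
put $P_{c',j}(t):=x_{1,j}(t)^{-1}c'^{-1}x_{2,j}(t)$. Then
$P_{c',j}=d_{y_j}^{-1}R\,d_{y_j}$, where
$$R(t)=\exp(-tX_{\sigma_1})\,m_{1,j}^{-1}c'^{-1}m_{2,j}\,\exp(tX_{\sigma_2})\ .$$
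The entries $\alpha,\beta,\gamma,\delta$ of a lift of $R$ to $SL(2,\R)$ satisfy
\begin{equation}\label{ode}
\alpha'=-\gamma-\sigma_2\beta\ ,\quad\beta'=\alpha-\delta\ ,\quad
\gamma'=\sigma_1\alpha-\sigma_2\delta\ ,\quad\delta'=\gamma+\sigma_1\beta\ .
\end{equation}
They belong to the solution space $E$ of a fixed linear differential equation of
order four with constant coefficients.

We claim that for large $j$ there is no $c'$ with $|P_{c',j}|<1$ on all of
$[0,1]$. Otherwise we find, along a subsequence, elements $c'_j$ for which
$|\beta|\le T'y_j$ on $[0,1]$. Since $E$ is finite-dimensional, all derivatives
of $\beta$ tend to zero, too. By (\ref{ode}) we obtain successively
$\alpha-\delta\to0$, $\gamma\to0$ and $\sigma_1\alpha-\sigma_2\delta\to0$. As the
determinant is one, this gives $R\to1$ in $G$ and $\sigma_1=\sigma_2$. Hence
$c_j'\to c_0$, and so $c_0\in\Gamma_2c\Gamma_1$. This contradicts (\ref{bad}).

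{\em Step 3: the time spent in $O$.} We use the Tur\'an--Nazarov inequality
\cite{nazarov}. It provides $C=C(E)$ such that
\begin{equation}\label{turan}
\big|\{t\in J\:|\:|z(t)|<\eta\sup\nolimits_J|z|\}\big|\le C\eta^{1/3}|J|
\end{equation}
for all $z\in E$ and all intervals $J\subset[0,1]$.

Fix a large $j$. Consider all pairs $(c',J)$ such that $J$ is a component of
$\{t\in[0,1]\:|\:|P_{c',j}(t)|<1\}$ which contains a point $t$ with
$x_{1,j}(t)\in\Gamma_1K'$. By $(*)$ this point lies in the interval of no other
pair. Among three intervals with a common point, one is covered by the other
two. Hence no point lies in more than two of our intervals, and $\sum|J|\le2$.

By Step 2 we have $\sup_J|P_{c',j}|=1$. Since $|P_{c',j}|$ is the maximum of the
absolute values of three elements of $E$, (\ref{turan}) shows that the set of
$t\in J$ with $|P_{c',j}(t)|<\eta$ has measure at most $C\eta^{1/3}|J|$. Thus
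$\nu_j(O)\le2C\eta^{1/3}$. We insert this into (\ref{port}) and let $\eta\to0$.
\hB

\subsection{Proof of Theorem \ref{corr}}

Let $f,f'$ be associated with $w,w'\in C_c^\infty(0,\infty)$, using the
parameters of $\phi$ and $\phi'$ respectively. Since $p$ and $q$ are coprime,
(\ref{four}) gives
\begin{eqnarray*}
I(\theta,y)&:=&\int_0^1W_f(\kappa^*\phi)(qt+\theta,qy)\,
\overline{W_{f'}(\kappa'^*\phi')(pt,py)}\,dt\\
&=&y\sqrt{pq}\,\sum_{m\ge1}a_{pm}\overline{a'_{qm}}\,
(w\overline{w'})(pqmy)\,e(pm\theta)\ .
\end{eqnarray*}
We show that $I(\theta_j,y_j)\to0$ whenever $y_j\to0$ and
$\theta_j\to\theta\in\Theta$.

Write $\kappa=mk_\sigma$ and $\kappa'=m'k_{\sigma'}$. We take
$\Gamma_1=\Gamma$, $\Gamma_2=\Gamma'$ and, according to (\ref{resc}),
$$m_{1,j}=g_{\theta_j}md_q\ ,\quad\sigma_1=q^2\sigma\ ,\qquad
m_{2,j}=m'd_p\ ,\quad\sigma_2=p^2\sigma'\ .$$
By Lemma \ref{approx},
$$I(\theta_j,y_j)=\int F_f\otimes\overline{F'_{f'}}\,d\nu_j+o(1)\ .$$
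The integrand is bounded and continuous. Its integral against the product
measure vanishes, because $F_f$ has integral zero.

If $\sigma_1=\sigma_2$ and $c_0\in\cC$, then $c_0$ has the first two properties
of Definition \ref{res}. Since $\theta$ is not resonant, it does not have the
third. We have $F'_{f'}(gu_r)=F'_{f'(\cdot-r)}(g)$, so the integrals against all
$\nu_{c_0,r}$ vanish as well. By Proposition \ref{limit} every limit point of
$I(\theta_j,y_j)$ is zero.

Since $\Theta$ is compact, this proves the theorem with an arbitrary cut-off
function in $C_c^\infty(0,\infty)$. By Proposition \ref{mean} and the
Cauchy--Schwarz inequality, the ranges $m\le\epsilon M$ and
$(1-\epsilon)M\le m\le M$ contribute $O(\epsilon M)+o(M)$ in absolute value. So
we can pass to the sharp cut-off.
\hB

\section{Commensurations}\label{comm}

In this section the two sets of data coincide. Our goal is the following result.

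\begin{prop}\label{few}
Assume that $\kappa$ is not modular, or that $\phi^c=0$. Then there is an
integer $Q\ge1$ with the following properties.
\begin{enumerate}
\item If $p\neq q$ are primes not dividing $Q$, then no $\theta\in\R$ is
resonant for $(p,q)$.
\item If $\theta\in\Q\setminus\Z$ has denominator prime to $Q$, then $\theta$ is
not resonant for $(1,1)$.
\end{enumerate}
\end{prop}

\subsection{Charts which are not modular}

Let $\Comm(\Gamma)\subset G$ be the commensurator. If $\Gamma$ is not arithmetic,
then $\Comm(\Gamma)$ is discrete by a theorem of Margulis \cite{margulis}. If
$\Gamma$ is arithmetic, then $\Comm(\Gamma)$ comes from the multiplicative group
of a quaternion algebra over a number field $k$. In particular,
$({\rm tr}\,c)^2\in k$ for all $c\in\Comm(\Gamma)$, see \cite[Section 8.4]{mr}.

\begin{lem}\label{finite}
If $\kappa$ is not modular, then the group
$\{\theta\in\Q/\Z\:|\:g_\theta\in\Comm(\Gamma)\}$ is finite.
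\end{lem}
\proof
This is clear if $\Comm(\Gamma)$ is discrete. So let $\Gamma$ be arithmetic and
$\sigma\ne0$. The ratio of the eigenvalues of $g_\theta$ is
$z_\theta=\exp(2\sqrt{-\sigma}\,\theta)$, and
$({\rm tr}\,g_\theta)^2=2+z_\theta+z_\theta^{-1}$. If
$\theta\in\Q\cap[0,1]$ and $g_\theta\in\Comm(\Gamma)$, then $z_\theta$ is
algebraic of degree at most $2[k:\Q]$. Its logarithmic height is $\theta$ times
that of $z_1$. By Northcott's theorem there are only finitely many such numbers.
Finally, $\theta\mapsto z_\theta$ is finite-to-one on $[0,1]$.
\hB

We now prove Proposition \ref{few} for charts which are not modular. Let $Q$ be
the order of the group in Lemma \ref{finite}. For the pair $(1,1)$ the element in
Definition \ref{res} must be $c=g_{-\theta}$. This gives the second assertion.

Now suppose that $\kappa(pt)=c\kappa(qt+\theta)$ with $p\ne q$ and
$c\in\Comm(\Gamma)$. Comparing Schwarzian derivatives we get
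$p^2\sigma=q^2\sigma$. So the chart is parabolic, and $\Gamma$ is not arithmetic.
The element $c$ is hyperbolic and shares a fixed point with the parabolic element
$g_1$. This is impossible in the discrete group $\Comm(\Gamma)$.
\hB

\subsection{The congruence kernel}\label{kernel}

Let $\cG:=PGL(2,\Q)^+\subset G$ be the commensurator of $PSL(2,\Z)$. For $Q\ge3$
we identify the principal congruence subgroup $\Gamma(Q)\subset SL(2,\Z)$ with
its image in $G$. Let $\widehat\Gamma(Q)$ be its closure in the profinite
completion $\widehat\Gamma$ of $PSL(2,\Z)$. The {\em congruence kernel} is
$$C:=\bigcap_Q\widehat\Gamma(Q)\ .$$
The open subgroups of $\widehat\Gamma$ containing $C$ are exactly the closures of
congruence subgroups.

Conjugation by $g\in\cG$ is an isomorphism between two congruence subgroups and
respects the congruence topology. It extends to their profinite completions and
induces an automorphism of $C$. Thus $\cG$ acts on the set of equivalence classes
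of irreducible continuous representations $\tau$ of $C$. Let $\cG_\tau$ be the
stabilizer of the class of $\tau$.

Let $\cH$ be the space of continuous bounded functions on $G$ which are left
invariant under some subgroup of finite index of $PSL(2,\Z)$. It carries the
normalized Petersson product. Both $\cG$ and $\widehat\Gamma$ act unitarily on
$\cH$, the latter with finite orbits. An element $g\in\cG$ maps the
$\tau$-isotypic subspace onto the $g\tau$-isotypic subspace.

The same groups act on the distributions which are invariant under some subgroup
of finite index. In the modular case $\phi^c$ is just the average of $\phi$ over
$C$. This average commutes with $\cG\supset\Gamma$, so $\phi^c$ is a cusp form for
$\Gamma$ and is independent of the choices. Moreover, $(\phi-\phi^c)^c=0$.

We will use the following two theorems. By $\A$, $\A_f$ and $\A_f^p$ we denote
the adeles of $\Q$, the finite adeles, and the finite adeles away from $p$.

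\begin{theorem}[Mennicke \cite{mennicke}, Serre \cite{serre}]\label{csp}
For every prime $p$, each subgroup of finite index of $SL(2,\Z[1/p])$ is a
congruence subgroup.
\end{theorem}

\begin{theorem}[Moore \cite{moore}]\label{moore}
A topological central extension of $SL(2,\A)$ by a finite group which splits over
$SL(2,\Q)$ and over $SL(2,\R)$ is trivial.
\end{theorem}

The next lemma and its proof follow Deligne \cite{deligne}.

\begin{lem}\label{split}
Let $Z$ be a topological central extension of $SL(2,\Q_p)$ by a finite group
$A_0$. If $Z$ splits over a subgroup $\Delta'\subset SL(2,\Z[1/p])$ of finite
index, then $Z$ is trivial.
\end{lem}
\proof
Let $s:\Delta'\to Z$ be a splitting, and let $\tilde H\subset Z$ be the preimage
of $SL(2,\Q)$. A conjugate of $s$ by an element of $\tilde H$ differs from $s$,
on a subgroup of finite index, by a homomorphism to $A_0$. So the two agree on a
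smaller subgroup of finite index.

Hence the groups $s(\Delta'')$, for $\Delta''\subset\Delta'$ of finite index,
form a basis of neighbourhoods of the identity for a group topology on
$\tilde H$. By Theorem \ref{csp} and strong approximation the completion $Z'$ of
$\tilde H$ is a central extension of $SL(2,\A_f^p)$ by $A_0$.

The quotient of $Z\times Z'$ by the diagonal copy of $A_0$ is a central extension
of $SL(2,\A_f)$ by $A_0$. The diagonal copy of $\tilde H$ splits it over
$SL(2,\Q)$. We take its product with $SL(2,\R)$ and apply Theorem \ref{moore}.
Its restriction to $SL(2,\Q_p)$, which is $Z$, is therefore trivial.
\hB

\begin{prop}\label{stab}
If $\tau$ is not the trivial representation, then there is $Q$ such that
$\cG_\tau\subset PGL(2,\Z_p)$ for all primes $p\nmid Q$.
\end{prop}
\proof
The stabilizer of the class of $\tau$ in $\widehat\Gamma$ is open and contains
$C$. Hence $\Gamma(Q)\subset\cG_\tau$ for some $Q\ge3$. Assume that $p\nmid Q$
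and $g\in\cG_\tau\setminus PGL(2,\Z_p)$. We show that the finite group
$A:=C/\ker\tau$ is trivial.

Let $\Delta$ be the principal congruence subgroup of level $Q$ in
$SL(2,\Z[1/p])$. Its closure in $SL(2,\A_f)$ is $SL(2,\Q_p)\times K$, where
$K\subset SL(2,\A_f^p)$ is compact. We first show that $\Delta\subset\cG_\tau$.

Let $H\subset SL(2,\Q)$ be the preimage of $\cG_\tau$, and let $\bar H$ be its
closure in $SL(2,\A_f)$. Since $H\supset\Gamma(Q)$, we have
$H=\bar H\cap SL(2,\Q)$ and $\bar H\supset SL(2,\Z_p)\times K$. As $g$ normalizes
$\bar H$, this group also contains $gSL(2,\Z_p)g^{-1}$. The latter is the
stabilizer of a different vertex of the Bruhat--Tits tree, and is not contained
in $SL(2,\Z_p)$. But $SL(2,\Z_p)$ is a maximal subgroup of $SL(2,\Q_p)$. Therefore
$\bar H\supset SL(2,\Q_p)\times K$, and $H\supset\Delta$.

Let $\widehat\Delta$ be the completion of $\Delta$ with respect to the subgroups
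of finite index of $\Gamma(Q)$. It contains $\widehat\Gamma(Q)$ as a compact open
subgroup, and $\widehat\Delta/C=SL(2,\Q_p)\times K$. Since
$\Delta\subset\cG_\tau$, the subgroup $\ker\tau$ is normal in $\widehat\Delta$.
With $E:=\widehat\Delta/\ker\tau$ we obtain an exact sequence
$$1\to A\to E\to SL(2,\Q_p)\times K\to1\ .$$
We regard $\Delta$ as a subgroup of $E$.

Let $Z$ be the centralizer of $A$ in the preimage of $SL(2,\Q_p)$. It is normal
in $E$. As $SL(2,\Q_p)$ has no proper subgroups of finite index, $Z$ is a central
extension of $SL(2,\Q_p)$ by the centre $A_0$ of $A$.

The preimage of $K$ is profinite. So it has an open subgroup $K'$ which
centralizes $A$ and meets $A$ trivially. For $k\in K'$ the commutator
$z\mapsto[k,z]$ is a homomorphism $Z\to A_0$. It factors through $SL(2,\Q_p)$ and
is therefore trivial. Thus $Z\times K'$ is a subgroup of finite index of $E$. The
projection to the first factor splits $Z$ over $\Delta\cap(Z\times K')$.

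By Lemma \ref{split} we have $Z=A_0\times L$ with $L=[Z,Z]\cong SL(2,\Q_p)$. The
closed subgroup $L$ is normal in $E$, and $E/L$ is a profinite group into which
$A$ injects. By Theorem \ref{csp} the homomorphism $\Delta\to E/L$ is continuous
for the congruence topology. Consequently its continuous extension
$\widehat\Gamma(Q)\to E/L$ is trivial on $C$. Hence $A=1$.
\hB

\subsection{Modular charts}

We now prove Proposition \ref{few} in the remaining case, where $\kappa$ is
modular and $\phi^c=0$. The functions $F_f\in\cH$ are all invariant under one open
normal subgroup of $\widehat\Gamma$, and their averages over $C$ vanish. So they
lie in the sum of the isotypic subspaces of finitely many non-trivial
representations $\tau_1,\dots,\tau_l$.

If $c\in\cG$ has the third property of Definition \ref{res}, then
$c\tau_i\cong\tau_j$ for some $i,j$. Hence $c$ belongs to one of finitely many
fixed cosets of the groups $\cG_{\tau_i}$. By Proposition \ref{stab} there is $Q$
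such that all these $c$ lie in $PGL(2,\Z_p)$ for every $p\nmid Q$.

We have $\kappa(t)=\omega t+\xi$, where $\omega>0$ is rational because
$g_1\in\cG$. We multiply $Q$ by the numerator and the denominator of $\omega$.
Suppose that $\kappa(pt)=c\kappa(qt+\theta)$ with $c\in\cG$.

If $p\ne q$ are primes not dividing $Q$, then $c$ is an affine map of slope
$p/q$, and so $c\notin PGL(2,\Z_p)$. If $p=q=1$, then $c=u_{-\omega\theta}$. For
$\theta$ as in the second assertion, this element does not lie in
$PGL(2,\Z_\ell)$, where $\ell$ is any prime factor of the denominator of
$\theta$. In neither case is $\theta$ resonant.
\hB

\section{Proof of Theorem \ref{main}}\label{fin}
\subsection{A bilinear criterion}

The following is a variant of K\'atai's criterion \cite{katai}. We apply the
Tur\'an--Kubilius argument with the weights $|a_n|^2$. This allows both sequences
to be unbounded.

\begin{prop}\label{katai}
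Let $(a_n)$ be a sequence, $v\ge0$ and $Q\ge1$. Assume that
\begin{equation}\label{k1}
\sum_{n\le N,\ d|n}|a_n|^2=\frac{vN}{d}+o(N)
\end{equation}
for every $d$ prime to $Q$, and that
\begin{equation}\label{k2}
\sup_{\theta\in\R}\Big|\sum_{m\le M}a_{pm}\overline{a_{qm}}\,e(m\theta)\Big|=o(M)
\end{equation}
for all primes $p\ne q$ not dividing $Q$. Then
$\sum_{n\le N}h(n)e(n\theta)a_n=o(N)$ uniformly in $h\in\cM_B$ and $\theta\in\R$.
\end{prop}
\proof
Let $S$ be the sum in question. Fix a non-empty finite set $\cP$ of primes not
dividing $Q$. All terms $o(N)$ below may depend on $\cP$, but they are uniform in
$h$ and $\theta$. Put
$$\omega(n):=\sharp\{p\in\cP\:|\:p|n,\ p^2\nmid n\}\ ,\qquad
L:=\sum_{p\in\cP}\Big(\frac1p-\frac1{p^2}\Big)\ .$$
Expanding the square and using (\ref{k1}) we get
$$\sum_{n\le N}|a_n|^2(\omega(n)-L)^2\le vLN+o(N)\ .$$
Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{tk}
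\Big|LS-\sum_{n\le N}\omega(n)h(n)e(n\theta)a_n\Big|\le\sqrt{BvL}\,N+o(N)\ .
\end{equation}

Let $\cP_j:=\cP\cap[2^j,2^{j+1})$. Since $h$ is multiplicative, the sum in
(\ref{tk}) equals $\sum_{j\ge1}T_j$, where
$$T_j:=\sum_{m\le2^{-j}N}h(m)
\sum_{\substack{p\in\cP_j\\p\nmid m,\ pm\le N}}h(p)\,e(pm\theta)\,a_{pm}\ .$$
We apply the Cauchy--Schwarz inequality in $m$:
$$|T_j|^2\le B\,2^{-j}N\sum_{p,q\in\cP_j}|h(p)h(q)|\,
\Big|\sum_{\substack{m\le N/\max(p,q)\\(m,pq)=1}}
a_{pm}\overline{a_{qm}}\,e((p-q)m\theta)\Big|\ .$$
The condition $(m,pq)=1$ can be expressed by additive characters modulo $pq$, and
$|h(p)|^2\le Bp$. So by (\ref{k2}) the terms with $p\ne q$ contribute $o(N)$ to
the double sum. By (\ref{k1}) the terms with $p=q$ contribute at most
$$\sum_{p\in\cP_j}|h(p)|^2\,\frac{vN}{p}+o(N)\le2BvN+o(N)\ .$$
Thus $|T_j|\le B\sqrt{2v}\,2^{-j/2}N+o(N)$. Only finitely many $\cP_j$ are
non-empty. Together with (\ref{tk}) we obtain
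$$\limsup_{N\to\infty}\ \sup_{h,\theta}\ \frac{|S|}{N}
\le\sqrt{\frac{Bv}{L}}+\frac{4B\sqrt v}{L}\ .$$
By the choice of $\cP$ we can make $L$ arbitrarily large.
\hB

\subsection{The two assertions}

For the first assertion of Theorem \ref{main} we replace $\phi$ by
$\phi-\phi^c$ if the chart is modular. Then Proposition \ref{few} applies. Let
$Q$ be the integer which it provides.

Theorem \ref{corr} with $\Theta=[0,1]$ gives (\ref{k2}). If $d$ is prime to $Q$,
then we write
$$\sum_{n\le N,\ d|n}|a_n|^2=\frac1d\sum_{j=0}^{d-1}\ \sum_{n\le N}|a_n|^2e(nj/d)\ .$$
The term $j=0$ is evaluated by Proposition \ref{mean}. The other terms are $o(N)$
by Theorem \ref{corr} with $p=q=1$ and $\Theta=\{j/d\}$. This is (\ref{k1}), and
Proposition \ref{katai} finishes the proof of the first assertion.

We turn to the second assertion. By the first one we can assume that
$\phi=\phi^c$. A change of $\xi$ multiplies $a_n$ by an additive character, so we
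can also assume that $\kappa(t)=\omega t$ with $\omega\in\Q$. Then
$d_\omega^*\phi$ is invariant under a congruence subgroup and under $u_1$, hence
under some $\Gamma_1(Q)$. The $a_n$ are the normalized Fourier coefficients of a
suitable $SO(2)$-finite matrix coefficient of $d_\omega^*\phi$, which is a
classical cusp form for $\Gamma_1(Q)$.

By the theory of newforms there are distinct newforms with normalized Hecke
eigenvalues $\lambda_1(n),\dots,\lambda_l(n)$ such that
$$a_{dm}=\sum_{j=1}^lC_j(d)\,\lambda_j(m)$$
whenever $d$ divides a power of $Q$ and $(m,Q)=1$. Rankin--Selberg theory gives
$$\sum_{m\le M,\ (m,Q)=1}\lambda_i(m)\overline{\lambda_j(m)}
=\delta_{ij}v_jM+o(M)\ ,\qquad v_j>0\ .$$
Choose $d$ and $j$ with $C_j(d)\ne0$. Define $h_0(dm):=\overline{\lambda_j(m)}$
for $(m,Q)=1$, and $h_0(n):=0$ for all other $n$. Then
$$\frac1N\sum_{n\le N}h_0(n)a_n\longrightarrow\frac{C_j(d)v_j}{d}\ne0\ .$$

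For $r\ge1$ the indicator function of $\{{\rm ord}_p(n)=r\}$ is the difference of
those of $\{{\rm ord}_p(n)\in\{0,r\}\}$ and $\{{\rm ord}_p(n)=0\}$. Therefore
$h_0$ is a finite linear combination of functions $h$ belonging to some $\cM_B$.
For each of them the limit of $\frac1N\sum_{n\le N}h(n)a_n$ exists, by the same
computation. One of these limits is not zero.
\hB

\subsection{Proofs of the corollaries}\label{kors}

\noindent{\it Proof of Corollary \ref{euler}.}\quad
By Proposition \ref{mean} the function $h(n):=\overline{a_n}$ lies in some
$\cM_B$. So Theorem \ref{main} gives
$$\sum_{n\le N}\overline{a_n}\,(a_n-a_n^c)=o(N)\ .$$
In the modular case the matrix coefficients of $\phi^c$ are orthogonal to those
of $\phi-\phi^c$. Theorem \ref{corr} with $p=q=1$ and $\Theta=\{0\}$ then shows
that $\sum_{n\le N}\overline{a^c_n}(a_n-a_n^c)=o(N)$.

In all cases we obtain $\sum_{n\le N}|a_n-a_n^c|^2=o(N)$, and Proposition
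\ref{mean} implies that $a_n=a_n^c$ for all $n$. Since $a_1=1$, the chart must be
modular.
\hB

\noindent{\it Proof of Corollary \ref{gauss}.}\quad
Let $f$ be associated with $w$. By (\ref{four}) the random variable in question
equals
$$q^{-\frac12}\sum_{b=0}^{q-1}W_f(\kappa^*\phi)\Big(\frac{t+b}{q},\frac1{qN}\Big)\ .$$
By Lemma \ref{approx} and (\ref{resc}) the summands are, up to $o(1)$, the values
of $F_f$ along $q$ curves in $\Gamma\backslash G$. Let $\nu$ be a limit, as
$N\to\infty$, of their joint laws on $(\Gamma\backslash G)^q$. It is
$U$-invariant.

If the prime $q$ is large, then by Lemma \ref{finite} and Proposition \ref{limit}
the projection of $\nu$ to each pair of factors is the product measure. This
product measure is ergodic, so the same holds for almost every ergodic component
of $\nu$. By Ratner's measure classification \cite{ratner91} such a component is
the invariant measure on an orbit of a closed subgroup of $G^q$. The Lie algebra
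of this subgroup surjects onto each pair of factors. As $\mathfrak{sl}(2,\R)$ is
simple, it is the whole Lie algebra. Hence $\nu$ is the product measure.

Thus the limit law for $N\to\infty$ is that of $q^{-1/2}(Z_1+\dots+Z_q)$, where
the $Z_b$ are independent and distributed like $F_f$. They are bounded, have mean
zero, and have variance $v\int|w|^2$ by Proposition \ref{mean}. Only positive
frequencies occur in (\ref{four}), so Lemmas \ref{approx} and \ref{equi} give
$\int F_f^2=0$. The assertion now follows from the central limit theorem.
\hB

\begin{thebibliography}{99}

\bibitem{berger} G. Berger, Hecke operators on noncongruence subgroups,
{\em C. R. Acad. Sci. Paris S\'er. I} 319 (1994), 915--919.

\bibitem{br2} J. Bernstein and A. Reznikov, Analytic continuation of
representations and estimates of automorphic forms, {\em Ann. of Math.} 150
(1999), 329--352.

\bibitem{br} J. Bernstein and A. Reznikov, Sobolev norms of automorphic
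functionals, {\em Int. Math. Res. Not.} (2002), 2155--2174.

\bibitem{bsz} J. Bourgain, P. Sarnak and T. Ziegler, Disjointness of M\"obius
from horocycle flows, in: {\em From Fourier analysis and number theory to Radon
transforms and geometry}, Springer, 2013, 67--83.

\bibitem{bo} U. Bunke and M. Olbrich, Regularity of invariant distributions,
arXiv preprint, 2001.

\bibitem{cpz} M. Cafferata, A. Perelli and A. Zaccagnini, An extension of the
Bourgain--Sarnak--Ziegler theorem with modular applications, {\em Q. J. Math.} 71
(2020), 359--377.

\bibitem{cdt} F. Calegari, V. Dimitrov and Y. Tang, The unbounded denominators
conjecture, {\em J. Amer. Math. Soc.} 38 (2025), 627--702.

\bibitem{dm} S. G. Dani and G. A. Margulis, Limit distributions of orbits of
unipotent flows and values of quadratic forms, {\em Adv. Soviet Math.} 16 (1993),
91--137.

\bibitem{deligne} P. Deligne, Extensions centrales non r\'esiduellement finies de
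groupes arithm\'etiques, {\em C. R. Acad. Sci. Paris S\'er. A} 287 (1978),
203--208.

\bibitem{ems} P. D. T. A. Elliott, C. J. Moreno and F. Shahidi, On the absolute
value of Ramanujan's $\tau$-function, {\em Math. Ann.} 266 (1984), 507--511.

\bibitem{em} A. Eskin and C. McMullen, Mixing, counting, and equidistribution in
Lie groups, {\em Duke Math. J.} 71 (1993), 181--209.

\bibitem{fg} \'E. Fouvry and S. Ganguly, Strong orthogonality between the
M\"obius function, additive characters and Fourier coefficients of cusp forms,
{\em Compos. Math.} 150 (2014), 763--797.

\bibitem{good} A. Good, Cusp forms and eigenfunctions of the Laplacian,
{\em Math. Ann.} 255 (1981), 523--548.

\bibitem{katai} I. K\'atai, A remark on a theorem of H. Daboussi, {\em Acta Math.
Hungar.} 47 (1986), 223--225.

\bibitem{mr} C. Maclachlan and A. W. Reid, {\em The arithmetic of hyperbolic
3-manifolds}, Springer, 2003.

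\bibitem{margulis} G. A. Margulis, {\em Discrete subgroups of semisimple Lie
groups}, Springer, 1991.

\bibitem{ms} J. Marklof and A. Str\"ombergsson, Equidistribution of Kronecker
sequences along closed horocycles, {\em Geom. Funct. Anal.} 13 (2003),
1239--1280.

\bibitem{mennicke} J. Mennicke, On Ihara's modular group, {\em Invent. Math.} 4
(1967), 202--228.

\bibitem{moore} C. C. Moore, Group extensions of $p$-adic and adelic linear
groups, {\em Publ. Math. IH\'ES} 35 (1968), 5--70.

\bibitem{nazarov} F. L. Nazarov, Local estimates for exponential polynomials and
their applications to inequalities of the uncertainty principle type,
{\em St. Petersburg Math. J.} 5 (1994), 663--717.

\bibitem{ratner83} M. Ratner, Horocycle flows, joinings and rigidity of products,
{\em Ann. of Math.} 118 (1983), 277--313.

\bibitem{ratner91} M. Ratner, On Raghunathan's measure conjecture, {\em Ann. of
Math.} 134 (1991), 545--607.

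\bibitem{rez} A. Reznikov, Rankin--Selberg without unfolding and bounds for
spherical Fourier coefficients of Maass forms, {\em J. Amer. Math. Soc.} 21
(2008), 439--477.

\bibitem{schmid} W. Schmid, Automorphic distributions for $SL(2,\R)$, in:
{\em Conf\'erence Mosh\'e Flato 1999, Vol. I}, Kluwer, 2000, 345--387.

\bibitem{serre} J.-P. Serre, Le probl\`eme des groupes de congruence pour $SL_2$,
{\em Ann. of Math.} 92 (1970), 489--527.

\bibitem{shah1} N. A. Shah, Limit distributions of expanding translates of
certain orbits on homogeneous spaces, {\em Proc. Indian Acad. Sci. Math. Sci.}
106 (1996), 105--125.

\bibitem{shah2} N. A. Shah, Limiting distributions of curves under geodesic flow
on hyperbolic manifolds, {\em Duke Math. J.} 148 (2009), 251--279.

\bibitem{thompson} J. G. Thompson, Hecke operators and noncongruence subgroups
(with a letter from J.-P. Serre), in: {\em Group theory (Singapore, 1987)},
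de Gruyter, 1989, 215--224.

\bibitem{yang} L. Yang, Equidistribution of expanding translates of curves in
homogeneous spaces with the action of $(SO(n,1))^k$, {\em Acta Math. Sin. (Engl.
Ser.)} 38 (2022), 205--224.

\end{thebibliography}
\end{document}
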